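\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=33mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\deq}{\mathrel{\mathop:}=}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\begin{center}
{\large\bf Delocalization in the Quantum Random Energy Model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
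\end{center}
\vspace{6mm}

\begin{center}
\begin{minipage}{0.85\textwidth}\footnotesize
We prove that the typical eigenstates of the quantum random energy model, the Anderson model on the hypercube $\{0,1\}^N$, are spread over exponentially many spin configurations, for every fixed nonzero transverse field. The main step is a lower bound on the imaginary part of the random subordination function of the model, exponentially close to the real axis. A small imaginary part would saturate a Cauchy--Schwarz inequality that the geometry of the cube keeps strict. As an application, we show that the quantum dynamics started from a classical configuration flips a positive fraction of the spins.

\vspace{2mm}
\noindent\textit{Keywords}: Quantum random energy model, subordination, delocalization

\noindent\textit{AMS Subject Classification (2020)}: 82B44, 47B80, 60B20
\end{minipage}
\end{center}
\vspace{4mm}

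\section{Introduction}

The quantum random energy model (QREM) is the simplest quantum spin glass. Each of the $2^N$ configurations of $N$ spins receives an independent centered Gaussian energy of variance $N$, and a transverse field $-\Gamma\sum_i\sigma_i^{\mathrm{x}}$ flips single spins. The Hamiltonian is thus an Anderson model on the hypercube. It is a standard test case for the question whether a disordered many-body system localizes in its configuration space.

In this paper, we answer this question for the typical eigenstates, those at infinite temperature. For every fixed $\Gamma>0$, however small, all but an arbitrarily small fraction of the eigenvectors give almost no weight to any set of $\mathrm{e}^{cN}$ configurations.

The classical model is due to Derrida~\cite{Der}. The free energy of its quantum version was computed by Goldschmidt~\cite{Gol} and established rigorously by Manai and Warzel~\cite{MW20}. Laumann, Pal and Scardicchio~\cite{LPS} predicted, from perturbation theory and numerics, that the center of the spectrum is delocalized for every $\Gamma>0$ and is separated from localized states by a mobility edge; see also~\cite{BLPS,BFSTV}. The closest rigorous work is~\cite{MW23}, where localized and delocalized eigenvectors are identified at the bottom of the spectrum. These states form an exponentially small fraction of the eigenbasis. To our knowledge, delocalization of the typical eigenvectors had not been proved for any $\Gamma>0$.

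For the Anderson model on trees, extended states were constructed by Klein~\cite{Kle}. Aizenman and Warzel~\cite{AW13} found a second mechanism, based on resonances between distant sites, and proposed hypercubes of growing dimension as a setting still to be analyzed; see Section~2.5 there. Resonances were subsequently studied on the complete graph~\cite{ASW} and in a criterion for continuous spectrum on general infinite graphs~\cite{AW16}. Absolutely continuous spectrum at weak disorder has recently been obtained on the hyperbolic square lattice~\cite{BO} and on $\mathbb{Z}^d$, $d\ge3$~\cite{OAI}. The results in~\cite{Kle,AW13,AW16,BO,OAI} concern a fixed infinite graph. The hypercube is finite, its degree grows, and it is full of short cycles. Moreover, we allow disorder of any fixed strength.

Our argument resembles an idea of Bao, Erd\H{o}s and Schnelli~\cite{BES} from the theory of free convolution. To control a resolvent on small scales, they bound the imaginary parts of the subordination functions from below. The negative reciprocal Stieltjes transform $F_\mu$ of a probability measure satisfies $\im F_\mu(\omega)\ge\im\omega$, which is a Cauchy--Schwarz inequality. It is strict unless $\mu$ is a point mass, whereas a subordination function with small imaginary part would make it nearly an equality; see Lemmas~3.1 and~3.3 in~\cite{BES}.

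We work with a subordination function that is random. The inequality is now
\begin{align}\label{CS}
 |\im G(x,y)|^2\le \im G(x,x)\,\im G(y,y)\,,
\end{align}
where $G$ is the Green function. The role of the non-degeneracy of $\mu$ is played by the expansion of the cube, which makes~\eqref{CS} strict by an exponentially small factor for distant $x$ and $y$. If the subordination function is almost real, then resonances of the type found in~\cite{AW13} bring~\eqref{CS} close to equality, with a probability proportional to the size of the off-diagonal entries of $G$. An elementary fact about three lines in a plane allows us to quantify this without any independence between different parts of the graph.

To reach a contradiction we need a lower bound on the off-diagonal entries at distances of order $N$. We obtain it at high energy, where a wave packet crosses the cube before it is scattered, and carry it to the center of the spectrum by subharmonicity. The use of subharmonicity to move such bounds between parameter values goes back to Herman~\cite{Her} and to Sorets and Spencer~\cite{SS}.

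\subsection{Notation}
We regard $Q\deq\{0,1\}^N$ as a group under addition modulo two, with origin $o$ and Hamming weight $|x|$. We set $S_r\deq\{x:|x|=r\}$ and $B_k\deq\{x:|x|\le k\}$. The symbol $\|\cdot\|$ denotes the norm of $\ell^2(Q)$ and the operator norm, $\delta_x$ are the basis vectors, and $\avg$ is the uniform average over a finite set. We write $t_\pm\deq\max(\pm t,0)$ and $\C^+\deq\{z:\im z>0\}$. Constants $C$ depend only on the law of the potential, unless subscripts or the text indicate otherwise, and may change from line to line. The notation $o(1)$ refers to $N\to\infty$ with all other parameters fixed.

\section{Main results}

\subsection{The model and its subordination function}
Let $\sigma_i$ be the operator on $\ell^2(Q)$ that flips the $i$-th coordinate. We consider
\begin{align}\label{model}
 H\deq A+V\,,\qquad\qquad A\deq\frac{1}{\sqrt N}\sum_{i=1}^N\sigma_i\,,
\end{align}
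where $V$ is diagonal with i.i.d.\ entries $V_x$. Their density $\varrho$ does not depend on $N$. We assume that it is even, continuous and strictly positive, and that $\varrho(v)\le C\mathrm{e}^{-v^2/C}$. We denote its variance by $\lambda^2$. The QREM, divided by $\Gamma\sqrt N$ and conjugated by the signs $(-1)^{|x|}$, is the case of Gaussian $\varrho$ with $\lambda=1/\Gamma$. The law of $H$ is invariant under translations of $Q$ and permutations of the coordinates.

For $z=E+\ii\eta\in\C^+$, let $G\equiv G(z)\deq(H-z)^{-1}$. This is a complex symmetric matrix, with entries $G(x,y)\equiv G(x,y;z)$. Let $G^{(x)}$ be the Green function of the restriction of $H$ to $Q\setminus\{x\}$, extended by zero, and set
\begin{align*}
 g_x\deq\delta_x-G^{(x)}A\delta_x\,,\qquad\qquad \omega_x\equiv\omega_x(z)\deq z+\langle A\delta_x,G^{(x)}A\delta_x\rangle\,.
\end{align*}
None of $G^{(x)}$, $g_x$, $\omega_x$ depends on $V_x$. The Schur complement formula gives
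\begin{align}\label{schur}
 G\delta_x=\frac{g_x}{V_x-\omega_x}\,,\qquad\qquad G(u,v)=G^{(x)}(u,v)+\frac{g_x(u)g_x(v)}{V_x-\omega_x}\,.
\end{align}
In particular, $G(x,x)=(V_x-\omega_x)^{-1}$. This has the form of the subordination relation for a sum of free variables, and we call $\omega_x$ the {\it subordination function} at $x$. No freeness will be used. From $\im G=\eta G^*G$ we get
\begin{align}\label{ward}
 \im\omega_x=\eta\|g_x\|^2\,,\qquad\qquad \eta\|G\delta_x\|^2=|G(x,x)|^2\,\im\omega_x\,.
\end{align}
Since $\|A\delta_x\|=1$, the function $\omega_x(z)-z$ is the Stieltjes transform of a probability measure. Together with the weak type $(1,1)$ inequality for the Hilbert transform, this yields
\begin{align}\label{weak}
 |\omega_x-z|\le\frac1\eta\,,\qquad\qquad \big|\{E\in\R:|\omega_x(E+\ii\eta)-E-\ii\eta|>t\}\big|\le\frac Ct\,,\qquad t>0\,.
\end{align}

\subsection{Lower bound on the subordination function}
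By~\eqref{ward} we always have $\im\omega_x\ge\eta$, and $\im\omega_x$ is of this order when $g_x$ is localized near $x$. Our first result shows that it is much larger, even for exponentially small $\eta$.

\begin{theorem}\label{thm omega}
Fix a compact interval $\mathcal{I}\subset\R$, an exponent $\beta\in(0,1)$ and $\alpha>0$. Then there is $c_0>0$, depending on these data and on $\varrho$, such that for every $c\in(0,c_0]$ we have, with $\eta\deq\mathrm{e}^{-cN}$,
\begin{align}
 \limsup_{N\to\infty}\int_{\mathcal{I}}\P\big(\im\omega_o(E+\ii\eta)\le\eta^\beta\big)\,\dd E\le\alpha\,.
\end{align}
\end{theorem}

\subsection{Applications}
The discriminant of the characteristic polynomial of $H$ is a nonzero polynomial in the $V_x$, so the spectrum is almost surely simple. Let $E_j$, $1\le j\le2^N$, be the eigenvalues and $u_j$ the normalized eigenvectors.

\subsubsection{Delocalization of eigenvectors}
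We measure the concentration of $u_j$ by
\begin{align*}
 M_j(c)\deq\max\Big\{\sum_{x\in S}|u_j(x)|^2\,:\,S\subset Q\,,\ |S|\le\mathrm{e}^{cN}\Big\}\,.
\end{align*}

\begin{theorem}\label{thm deloc}
For every $\alpha>0$ there is $c>0$, depending on $\alpha$ and $\varrho$, such that
\begin{align}\label{deloc}
 \E\,\frac{1}{2^N}\sum_jM_j(c)\le\alpha
\end{align}
for all sufficiently large $N$. In particular, this holds for the QREM with any fixed $\Gamma>0$.
\end{theorem}

By Markov's inequality, with probability at least $1-\alpha^{1/3}$, all but a fraction $\alpha^{1/3}$ of the eigenvectors have weight at most $\alpha^{1/3}$ on every set of at most $\mathrm{e}^{cN}$ configurations. Their participation entropy $-\sum_x|u_j(x)|^2\log|u_j(x)|^2$ is therefore of order $N$ when $\alpha$ is small.

\begin{remark}
The exponent $c$ given by the proof is small, and it decreases with $\alpha$. We do not prove full ergodicity, which would correspond to any $c<\log2$. Nor do we locate the mobility edge predicted in~\cite{LPS}. It lies at energies of order $\sqrt N$ in the normalization~\eqref{model}, where only exponentially few of the eigenvalues are found.
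\end{remark}

\subsubsection{Application to the dynamics}
The second consequence is that the system does not remain close to its initial configuration.

\begin{corollary}\label{cor dyn}
For every $\alpha>0$ there is $c'>0$ such that, for all sufficiently large $N$,
\begin{align*}
 \E\lim_{T\to\infty}\frac1T\int_0^T\sum_{|x|\le c'N}\big|\langle\delta_x,\mathrm{e}^{-\ii tH}\delta_o\rangle\big|^2\,\dd t\le\alpha\,.
\end{align*}
\end{corollary}

\subsection{Organization of the paper}
In Section~\ref{s strict}, we show that~\eqref{CS} is strict and that an almost real subordination function works against this. In Section~\ref{s omega}, we prove Theorem~\ref{thm omega}, assuming a lower bound on the Green function. Theorem~\ref{thm deloc} and Corollary~\ref{cor dyn} are derived in Section~\ref{s deloc}. The lower bound is proved in the final Section~\ref{s lower}.

\section{Strictness and saturation of the inequality~\eqref{CS}}\label{s strict}

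Throughout this section $z=E+\ii\eta\in\C^+$ is fixed. Let $\Pi_x$ be the orthogonal projection onto the line spanned by $G\delta_x$. By~\eqref{schur}, it does not depend on $V_x$. The ratio of the two sides of~\eqref{CS} is
\begin{align}
 \mathcal{C}(x,y)\deq\Tr\Pi_x\Pi_y=\frac{|\langle G\delta_x,G\delta_y\rangle|^2}{\|G\delta_x\|^2\|G\delta_y\|^2}\in[0,1]\,.
\end{align}

\subsection{Averaging over one site}
We start with three estimates of a kind familiar from the fractional moment method~\cite{AM}.

\begin{lemma}\label{lem site}
Let $v$ have density $\varrho$, and let $\omega\in\C^+$, $\xi_0,\xi_1\in\C$. Then
\begin{align}\label{site 1}
 \E\,|v-\omega|^{-1/2}\le\frac{C}{(1+|\omega|)^{1/2}}\,,\qquad\qquad \E\,\Big|\xi_0+\frac{\xi_1}{v-\omega}\Big|^{1/2}\ge\frac{|\xi_1|^{1/2}}{C(1+|\omega|)}\,.
\end{align}
Moreover, for $0<t\le1/2$ and $R>0$,
\begin{align}\label{site 2}
 \P\Big(\Big|\xi_0+\frac{\xi_1}{v-\omega}\Big|<t\,\Big|\frac{\xi_1}{v-\omega}\Big|\,,\ |v-\omega|\le R\Big)\le CtR\,.
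\end{align}
\end{lemma}

\begin{proof}
For $|\omega|\le2$, the first bound holds because $\varrho$ is bounded. For $|\omega|>2$, the region $|v|\le|\omega|/2$ contributes at most $(|\omega|/2)^{-1/2}$, and its complement contributes at most $C\mathrm{e}^{-|\omega|^2/C}$.

For the second bound, write $h(v)\deq\xi_0(v-\omega)+\xi_1=h_0+h_1v$. Then $|\xi_1|=|h(\omega)|\le(|h_0|+|h_1|)(1+|\omega|)$. By homogeneity and compactness, $\int_{-1}^1|h|^{1/2}\ge(|h_0|+|h_1|)^{1/2}/C$. It remains to note that on $[-1,1]$ we have $|v-\omega|\le1+|\omega|$ and $\varrho\ge1/C$.

On the event in~\eqref{site 2} we have $|h(v)|<t|\xi_1|$, hence $|\xi_0|>|\xi_1|/(2R)$. Thus $v$ lies within distance $2tR$ of the point $\omega-\xi_1/\xi_0$, which has probability at most $CtR$.
\end{proof}

\subsection{Strictness}
The next lemma uses only the expansion of the cube and the bound $\|G\|\le1/\eta$. The latter is very poor, but we apply it to a high convolution power and then take a root. This is a variant of the power trick for matrix coefficients in~\cite{CHH}. On trees, the supermultiplicativity used in the first part appears in~\cite{AW13}.

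\begin{lemma}\label{lem strict}
Let $1\le r\le N/2$, let $m$ be a power of $2$, and set
\begin{align}\label{theta}
 \Theta\deq\Big(\frac{4mr}{N}\Big)^{r/2}\eta^{-1/m}\,.
\end{align}
Then
\begin{align}\label{upper}
 \E\,|G(o,x)|^{1/2}\le C\,\Theta^{1/2}\,,\qquad\qquad x\in S_r\,.
\end{align}
If in addition $|z|\le\sqrt N$, then
\begin{align}\label{strict}
 \avg_{x,y\in S_r}\E\,\mathcal{C}(x,y)\le CN\,\Theta^2\,.
\end{align}
\end{lemma}

\begin{proof}
Let $q$ be the uniform probability measure on $S_r$. Then $\|q^{*m}\|^2=q^{*2m}(o)$ is the probability that $2m$ independent uniform $r$-subsets of $\{1,\ldots,N\}$ cover every index an even number of times. We generate them from $2mr$ independent uniform indices, conditioned to be distinct within each block of length $r$. The conditioning event has probability at least $(1-r/N)^{2mr}\ge4^{-mr}$. Without conditioning, the indices can be matched in equal pairs with probability at most $(2mr-1)!!\,N^{-mr}\le(mr/N)^{mr}$. Hence
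\begin{align}\label{return}
 \|q^{*m}\|^2\le(4mr/N)^{mr}\,,\qquad\text{that is,}\qquad \|q^{*m}\|/\eta\le\Theta^m\,.
\end{align}

For a probability measure $p$ on $Q$, set
\begin{align*}
 F(p)\deq\sum_xp(x)\,\E\,|G(o,x)|^{1/2}\,,\qquad\qquad Y\deq\frac{\sum_xp(x)|g_o(x)|^{1/2}}{(1+|\omega_o|)^{1/2}}\,.
\end{align*}
We integrate over $V_o$, using~\eqref{schur} at the site $o$ and~\eqref{site 1}. This gives $F(p)\le C\,\E Y$ and, by translation invariance,
\begin{align*}
 F(p*p)=\sum_{x,y}p(x)p(y)\,\E\,|G(x,y)|^{1/2}\ge\frac1C\,\E Y^2\,.
\end{align*}
Thus $F(p)^2\le C_1F(p*p)$ with a constant $C_1\ge1$. Iterating, we find $F(q)\le C_1F(q^{*m})^{1/m}$. By Jensen's and the Cauchy--Schwarz inequality, $F(q^{*m})\le(\|q^{*m}\|/\eta)^{1/2}$. Now~\eqref{upper} follows from~\eqref{return} and permutation invariance.

Next, let $\phi(x)\deq\E\,\mathcal{C}(o,x)$, so that $\E\,\mathcal{C}(x,y)=\phi(x+y)$. Since $(\Tr\Pi_x\Pi_y)_{x,y}$ is a Gram matrix, $\phi$ is positive definite, and $\phi(o)=1$. Therefore $\phi=\sum_\chi\nu(\chi)\chi$ with a probability measure $\nu$ on the characters of $Q$. Let $\widehat q(\chi)\deq\sum_xq(x)\chi(x)\in\R$. By Jensen's inequality, the left side of~\eqref{strict} equals
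\begin{align}\label{jensen}
 \sum_\chi\nu(\chi)\,\widehat q(\chi)^2\le\Big(\sum_\chi\nu(\chi)\,\widehat q(\chi)^{2m}\Big)^{1/m}=\Big(\sum_xq^{*2m}(x)\phi(x)\Big)^{1/m}.
\end{align}
We have $q^{*2m}(x)\le\|q^{*m}\|^2$. Further, $\|G\delta_x\|\ge1/\|H-z\|$, and so
\begin{align*}
 \sum_x\mathcal{C}(o,x)\le\|H-z\|^2\,\frac{\|G^*G\delta_o\|^2}{\|G\delta_o\|^2}\le\frac{\|H-z\|^2}{\eta^2}\,.
\end{align*}
Finally, $\|A\|=\sqrt N$ and $\E\max_xV_x^2\le CN$, hence $\sum_x\phi(x)\le CN/\eta^2$. Inserting these bounds and~\eqref{return} into~\eqref{jensen} proves~\eqref{strict}.
\end{proof}

\subsection{Saturation by resonances}
We now give the opposite estimate. The resonant events and the second moment method follow the strategy of~\cite{AW13,AW16}. The difference lies in the treatment of two simultaneous resonances, which we bound directly by $\mathcal{C}(x,y)$.

\begin{proposition}\label{prop res}
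Let $1\le r\le N$, $K\ge1$ and $0<\delta\le1$, and set $\kappa\deq1/(16K^2)$. For $x\in S_r$, let $\mathcal{B}_x$ be the event that $\delta\le|G(o,x)|\le K$ and that
\begin{align*}
 |G(y,y)|\le K\,,\qquad|\omega_y|\le K\,,\qquad\im\omega_y\le\kappa\delta\,,\qquad\qquad y\in\{o,x\}\,.
\end{align*}
Then $p\deq\P(\mathcal{B}_x)$, which is the same for all $x\in S_r$, satisfies
\begin{align}\label{res}
 \delta p^2\le C_K\avg_{x,y\in S_r}\E\,\mathcal{C}(x,y)\,.
\end{align}
\end{proposition}

\begin{proof}
Define the events
\begin{align*}
 \mathcal{A}_x&\deq\big\{|\omega_x|\le K\,,\ \im\omega_x\le\kappa\delta\,,\ |g_x(o)|\ge\delta/K\,,\ \|G^{(x)}\delta_o\|\le2K\|g_x\|\big\}\,,\\
 \mathcal{R}_x&\deq\mathcal{A}_x\cap\big\{|V_x-\re\omega_x|\le\kappa\delta\big\}\,.
\end{align*}
Note that $\mathcal{A}_x$ does not depend on $V_x$, and that by~\eqref{schur}
\begin{align}\label{column}
 G\delta_o=G^{(x)}\delta_o+G(o,x)\,g_x\,,\qquad\qquad G(o,x)=G(x,x)\,g_x(o)\,.
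\end{align}
Translation by $x$ exchanges $o$ and $x$ and preserves $\mathcal{B}_x$. Hence $\mathcal{B}_x\cap\{\|G\delta_o\|\le\|G\delta_x\|\}$ has probability at least $p/2$. By~\eqref{column} and $\|G\delta_x\|=|G(x,x)|\|g_x\|$, this event is contained in $\mathcal{A}_x$. As $\varrho$ is bounded below on $[-K-1,K+1]$, integration over $V_x$ gives
\begin{align}\label{first}
 \P(\mathcal{R}_x)\ge\delta p/C_K\,.
\end{align}

On $\mathcal{R}_x$ we have $|V_x-\omega_x|\le2\kappa\delta$, so that $|G(o,x)|\ge8K$ and $\|G^{(x)}\delta_o\|\le\frac14\|G(o,x)g_x\|$. By~\eqref{column}, the sine of the angle between $G\delta_o$ and $g_x$ is then at most $1/4$. In other words, $\|\Pi_o-\Pi_x\|\le1/4$. Consequently,
\begin{align}\label{close}
 \|\Pi_x-\Pi_y\|\le1/2\qquad\text{on}\quad\mathcal{R}_x\cap\mathcal{R}_y\,.
\end{align}

Let $x\ne y$, and let $V_x'$, $V_y'$ be independent copies of $V_x$, $V_y$. Denote by $\Pi_x'$ the projection $\Pi_x$ computed with $V_y'$ in place of $V_y$, and by $\Pi_y'$ the projection $\Pi_y$ computed with $V_x'$ in place of $V_x$. The two-dimensional space
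\begin{align*}
 \big\{\psi\in\ell^2(Q)\,:\,(H-z)\psi\text{ vanishes outside }\{x,y\}\big\}
\end{align*}
depends neither on $V_x$ nor on $V_y$, so it contains the ranges of all four projections. Three lines in a plane cannot be nearly orthogonal to each other~\cite{Wel}. Indeed, $\Pi_x+\Pi_x'+\Pi_y'$ has trace $3$ and rank at most $2$, so its square has trace at least $9/2$. This means that
\begin{align*}
 \Tr\Pi_x\Pi_x'+\Tr\Pi_x\Pi_y'+\Tr\Pi_x'\Pi_y'\ge3/4\,.
\end{align*}
On $\mathcal{R}_x\cap\mathcal{R}_y$ we may replace $\Pi_x$ by $\Pi_y$ in the first term, at a cost of at most $1/2$; see~\eqref{close}. Thus
\begin{align*}
 \one(\mathcal{R}_x\cap\mathcal{R}_y)\le4\,\one(\mathcal{R}_y)\Tr\Pi_x'\Pi_y+4\,\one(\mathcal{R}_x)\big(\Tr\Pi_x\Pi_y'+\Tr\Pi_x'\Pi_y'\big)\,.
\end{align*}
Each of the three traces has the same law as $\mathcal{C}(x,y)$. The first does not depend on $V_y$, and the other two do not depend on $V_x$. Conditionally on all variables other than $V_x$, the event $\mathcal{R}_x$ has probability at most $C\delta$, and likewise for $y$. Therefore
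\begin{align}\label{second}
 \P(\mathcal{R}_x\cap\mathcal{R}_y)\le C\delta\,\E\,\mathcal{C}(x,y)\,.
\end{align}
This also holds for $x=y$, since $\mathcal{C}(x,x)=1$. Applying $(\E Z)^2\le\E Z^2$ to $Z\deq\avg_{x\in S_r}\one(\mathcal{R}_x)$, we obtain~\eqref{res} from~\eqref{first} and~\eqref{second}.
\end{proof}

\section{Proof of Theorem~\ref{thm omega}}\label{s omega}

\subsection{Outline of proof}
We work at a distance $r\approx\eps N$, with $\eps$ small. Up to factors $\eps^{ar}$ with small $a$, the quantity $\Theta$ in~\eqref{theta} is then $\eps^{r/2}$, and so is $|S_r|^{-1/2}$. The following proposition shows that the upper bound~\eqref{upper} is attained at some point of the disc
\begin{align*}
 \mathcal{D}\deq\{z\in\C:|z-2\ii|\le1/2\}\,.
\end{align*}

\begin{proposition}\label{prop lower}
Fix $\eps\in(0,1/4)$. For all large $N$ there are an integer $r\in[\eps N,2\eps N]$ and a point $z_*\in\mathcal{D}$, both deterministic, such that, for $x\in S_r$,
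\begin{align*}
 \P\big(|G(o,x;z_*)|<|S_r|^{-1/2}\mathrm{e}^{-\eps N}\big)=o(1)\,.
\end{align*}
\end{proposition}

By subharmonicity, $|G(o,x)|$ must then exceed $\delta=\eps^{3r/4}$ at most energies on the line $\im z=\eta$. If $\im\omega_o$ were much smaller than $\delta$, Proposition~\ref{prop res} would show that the average of $\mathcal{C}$ is at least of order $\eps^{3r/4}$. By Lemma~\ref{lem strict}, it is at most about $\eps^r$.

Proposition~\ref{prop lower} is proved in Section~\ref{s lower}.

\subsection{From the disc to the real axis}

\begin{proof}[Proof of Theorem~\ref{thm omega}]
Let $a\in(0,1/10)$, set $b\deq6/\beta$, and let $m$ be a power of $2$ with $b/m\le a/2$. Let $\eps\in(0,1/4)$ be so small that
\begin{align}\label{eps small}
 (8m)^{1/2}\le\eps^{-a/2}\,,\qquad\qquad a\log(1/\eps)\ge3\,.
\end{align}
Take $r$ and $z_*$ from Proposition~\ref{prop lower}, fix $x\in S_r$, and set
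\begin{align*}
 \eta\deq\eps^{b\eps N}\,,\qquad\qquad\delta\deq\eps^{3r/4}\,,\qquad\qquad\Theta_*\deq\eps^{(1/2-a)r}\,.
\end{align*}
Since $\eps N\le r\le2\eps N$, we have $\eta^\beta\le\delta^4$ and $\Theta\le(8m\eps)^{r/2}\eps^{-br/m}\le\Theta_*$. Unless indicated otherwise, all quantities below are evaluated at $z=E+\ii\eta$.

{\it Step 1. Lower bound on $G(o,x)$.}
Let $\varpi$ be the harmonic measure of the half-plane $\{\im z>\eta\}$ seen from $z_*$, regarded as a measure in the variable $E$. Its density on $\mathcal{I}$ is at least $1/C_{\mathcal{I}}$. Set $X(E)\deq\log(\Theta_*/|G(o,x)|)$. By~\eqref{upper}, for every $E\in\R$,
\begin{align}\label{negative}
 \E\,X(E)_-\le2\,\E\big(|G(o,x)|/\Theta_*\big)^{1/2}\le C\,.
\end{align}
The function $G(o,x;\,\cdot\,)$ is bounded and analytic on $\{\im z\ge\eta\}$. Hence, on the event $\Omega\deq\{|G(o,x;z_*)|\ge|S_r|^{-1/2}\mathrm{e}^{-\eps N}\}$,
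\begin{align*}
 \int X\,\dd\varpi\le\log\frac{\Theta_*}{|G(o,x;z_*)|}\le ar\log(1/\eps)+\frac{3r}{2}\,,
\end{align*}
where we used $|S_r|\le(\mathrm{e}/\eps)^r$. With~\eqref{eps small} and~\eqref{negative}, we get $\E\,\one(\Omega)\int X_+\,\dd\varpi\le2ar\log(1/\eps)$ for large $N$. If $|G(o,x)|<\delta$, then $X>\frac r4\log(1/\eps)$. Markov's inequality and Proposition~\ref{prop lower} therefore give
\begin{align}\label{step1}
 \int_{\mathcal{I}}\P\big(|G(o,x)|<\delta\big)\,\dd E\le C_{\mathcal{I}}\,a+o(1)\,.
\end{align}

{\it Step 2. Exceptional events.}
For $K\ge1$, let $\mathcal{T}$ be the event that $|G(o,x)|$, $|G(o,o)|$, $|G(x,x)|$, $|\omega_o|$ and $|\omega_x|$ are all at most $K$. We have $\P(|G(y,y)|>K)\le C/K$ by integration over $V_y$. Using also~\eqref{weak} and~\eqref{upper}, we find
\begin{align}\label{step2}
 \int_{\mathcal{I}}\P(\mathcal{T}^{\mathrm{c}})\,\dd E\le\frac{C_{\mathcal{I}}}{K}+o(1)\,.
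\end{align}
Next, let $\mathcal{N}$ be the event that $\|G\delta_o\|<\delta^{1/4}|G(o,x)|\,\|g_x\|$. We take the scalar product of~\eqref{column} with $g_x/\|g_x\|$ and apply~\eqref{site 2} to the variable $V_x$, with $\xi_1=g_x(o)\|g_x\|$, $t=\delta^{1/4}$ and $R=K+\delta^{-1/8}$. This yields, uniformly in $E$,
\begin{align}\label{step2b}
 \P(\mathcal{N}\cap\mathcal{T})\le C\delta^{1/4}(K+\delta^{-1/8})+\P(|V_x|>\delta^{-1/8})=o(1)\,.
\end{align}

{\it Step 3. Conclusion.}
Suppose that $\im\omega_o\le\delta^4$ and $|G(o,x)|\ge\delta$, and that $\mathcal{T}\setminus\mathcal{N}$ occurs. By~\eqref{ward},
\begin{align*}
 \delta^{5/2}\,\im\omega_x\le\eta\|G\delta_o\|^2\le K^2\delta^4\,.
\end{align*}
For large $N$, both $\im\omega_o$ and $\im\omega_x$ are thus at most $\kappa\delta$, and the event $\mathcal{B}_x$ of Proposition~\ref{prop res} occurs. On the other hand,~\eqref{strict} and~\eqref{res} show that, uniformly in $E\in\mathcal{I}$,
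\begin{align*}
 \P(\mathcal{B}_x)^2\le C_KN\,\Theta_*^2/\delta=C_KN\eps^{(1/4-2a)r}=o(1)\,.
\end{align*}
Combining this with~\eqref{step1}--\eqref{step2b}, we arrive at
\begin{align*}
 \limsup_{N\to\infty}\int_{\mathcal{I}}\P\big(\im\omega_o\le\eta^\beta\big)\,\dd E\le C_{\mathcal{I}}\Big(a+\frac1K\Big)\,.
\end{align*}
We choose $a$ and $K$ so that the right side is at most $\alpha$. The estimate then holds for all sufficiently small $\eps$. Since $\eta=\mathrm{e}^{-cN}$ with $c=b\eps\log(1/\eps)$, it holds for all sufficiently small $c$.
\end{proof}

\section{Proof of Theorem~\ref{thm deloc} and Corollary~\ref{cor dyn}}\label{s deloc}

Let $\mu_o\deq\sum_j|u_j(o)|^2\delta_{E_j}$ be the spectral measure at $o$. We use the spectral averaging formula for rank-one perturbations~\cite{SW}: with all $V_x$, $x\ne o$, held fixed, $\int_\R\mu_o(J)\,\dd V_o=|J|$ for every Borel set $J\subset\R$.

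\begin{proof}[Proof of Theorem~\ref{thm deloc}]
Since $\E\int E^2\,\dd\mu_o(E)=1+\lambda^2$, there is a compact interval $\mathcal{I}$ with $\E\,\mu_o(\R\setminus\mathcal{I})\le\alpha/4$. Let $\eta\deq\mathrm{e}^{-4cN}$ and
\begin{align*}
 J\deq\big\{E\in\mathcal{I}\,:\,\im\omega_o(E+\ii\eta)\le\eta^{1/2}\big\}\,.
\end{align*}
This random set does not depend on $V_o$. By spectral averaging and Theorem~\ref{thm omega}, we have $\E\,\mu_o(J)\le\|\varrho\|_\infty\E|J|\le\alpha/4$ if $c$ is small and $N$ is large. For $E_j\in\mathcal{I}\setminus J$,
\begin{align*}
 |u_j(o)|^2\le\eta\,\im G(o,o;E_j+\ii\eta)\le\frac{\eta}{\im\omega_o(E_j+\ii\eta)}\le\mathrm{e}^{-2cN}\,.
\end{align*}
By translation invariance, it follows that
\begin{align*}
 \E\,\frac{1}{2^N}\sum_j\sum_x|u_j(x)|^2\,\one\big(|u_j(x)|^2>\mathrm{e}^{-2cN}\big)\le\E\,\mu_o\big(J\cup(\R\setminus\mathcal{I})\big)\le\frac\alpha2\,.
\end{align*}
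The remaining sites contribute at most $\mathrm{e}^{-cN}$ to $M_j(c)$. This proves~\eqref{deloc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor dyn}]
Take $c$ from Theorem~\ref{thm deloc}, and $c'$ so small that $|B_{c'N}|\le\mathrm{e}^{cN}$. As the spectrum is simple, the time average equals
\begin{align*}
 \sum_j|u_j(o)|^2\sum_{|x|\le c'N}|u_j(x)|^2\le\sum_j|u_j(o)|^2M_j(c)\,.
\end{align*}
The expectation of the right side is unchanged if $o$ is replaced by any other site. Averaging over this site, we obtain the left side of~\eqref{deloc}.
\end{proof}

\section{Lower bound on the Green function and proof of Proposition~\ref{prop lower}}\label{s lower}

In this section $\eps\in(0,1/4)$ is fixed, constants may depend on it, and $N$ is large. We write $\langle h\rangle_{\mathcal{D}}$ for the area average of a function $h$ over $\mathcal{D}$.

\subsection{Propagation at high energy}
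At large $|z|$, the main effect of the potential on a deterministic vector is a shift of the spectral parameter.

\begin{lemma}\label{lem high}
Let $z\in\C^+$ with $|z|\ge1$, and set $\zeta\deq z-\lambda^2/z\in\C^+$. Let $f\in\ell^2(Q)$ be deterministic and $\varphi\deq(A-\zeta)^{-1}f$. Then
\begin{align}\label{high}
 \E\,\|G(z)f-\varphi\|^2\le C\Big(\frac{1}{|z|}+\frac{1}{|z|^3\,\im z}\Big)^2\|\varphi\|^2\,.
\end{align}
\end{lemma}

\begin{proof}
Set $W_1\deq HV-\lambda^2=AV+(V^2-\lambda^2)$ and
\begin{align*}
 W_2\deq HW_1=A^2V+A(V^2-\lambda^2)+VAV+(V^3-\lambda^2V)\,.
\end{align*}
For $\Phi\deq\varphi+z^{-1}V\varphi+z^{-2}W_1\varphi+z^{-3}W_2\varphi$, a telescoping sum gives
\begin{align*}
 (H-z)\Phi=(A-\zeta)\varphi+z^{-3}HW_2\varphi=f+z^{-3}HW_2\varphi\,.
\end{align*}
It therefore suffices to show that $\E\|W\varphi\|^2\le C\|\varphi\|^2$ for $W=V,W_1,W_2,HW_2$.

Each of these operators is a sum of terms of the form $V^iA^jU$, with $0\le i\le2$, $0\le j\le3$ and $U\in\{V,V^2-\lambda^2,V^3-\lambda^2V\}$, and possibly of the term $AVAV$. The diagonal entries $U_y$ are independent and centered, since $\varrho$ is even. In $(V^iA^jU\varphi)(x)=V_x^i\sum_yA^j(x,y)U_y\varphi(y)$ we separate the term $y=x$ from the others, and get
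\begin{align*}
 \E\|V^iA^jU\varphi\|^2\le C\sum_{x,y}A^j(x,y)^2|\varphi(y)|^2=C\,A^{2j}(o,o)\|\varphi\|^2\,.
\end{align*}
Here $A^{2j}(o,o)\le(2j-1)!!\le15$. For the last term, the products $V_xV_y$ belonging to different edges $\{x,y\}$ are orthogonal. Since $\|A\delta_x\|=1$,
\begin{align*}
 \E\|AVAV\varphi\|^2=\frac{\lambda^4}{N}\sum_{\{x,y\}}\big\|\varphi(y)A\delta_x+\varphi(x)A\delta_y\big\|^2\le2\lambda^4\|\varphi\|^2\,.\qquad\qedhere
\end{align*}
\end{proof}

We apply this to a wave packet of energy of order $N^{1/5}$, which starts within distance
\begin{align*}
 k\deq\lceil N^{9/20}\rceil
\end{align*}
of the origin. Set $\tau\deq N^{-1/2}$.

\begin{lemma}\label{lem packet}
There are an integer $r\in[\eps N,2\eps N]$, a point $z_0$ with $|z_0|\le CN^{1/5}$ and $\im z_0\ge\tau/2$, and a vector $f_0$ supported in $B_k$ with $\|f_0\|\le1$, all deterministic, such that the set
\begin{align*}
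 \mathcal{X}\deq\big\{x\in S_r\,:\,|(G(z_0)f_0)(x)|\ge N^{-2}|S_r|^{-1/2}\big\}
\end{align*}
satisfies $|\mathcal{X}|\ge(1-N^{-1/10})|S_r|$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $\theta\deq N^{-3/10}$, and consider the normalized product state $f(x)\deq(\cos\theta)^{N-|x|}(\sin\theta)^{|x|}$. The spectral measure of $A$ in this state has mean $s_0\deq\sqrt N\sin2\theta=(2+o(1))N^{1/5}$ and variance $\cos^22\theta\le1$. Under the probability measure $|f|^2$, the weight $|x|$ is binomial with mean at most $N^{2/5}$. Hence $f_0\deq\one_{B_k}f$ satisfies $\|f-f_0\|^2\le\mathrm{e}^{-k}$.

The state $\mathrm{e}^{-\ii tA}f$ is again a product state. With $u\deq t/\sqrt N$, each coordinate equals $1$ with probability $\cos^2u\sin^2\theta+\sin^2u\cos^2\theta$. Let $\Lambda\deq\{x:\eps N\le|x|\le2\eps N\}$. By the law of large numbers, $\|\one_\Lambda\mathrm{e}^{-\ii tA}f\|=1-o(1)$, uniformly for $u\in(0,\pi/2)$ with $\sin^2u\in[5\eps/4,7\eps/4]$. For $\varphi_s\deq(A-s-\ii\tau)^{-1}f$, Plancherel's theorem thus gives
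\begin{align*}
 \int_\R\|\one_\Lambda\varphi_s\|^2\,\dd s=2\pi\int_0^\infty\mathrm{e}^{-2\tau t}\|\one_\Lambda\mathrm{e}^{-\ii tA}f\|^2\,\dd t\ge\frac{\sqrt N}{C}\,,\qquad\quad\int_\R\|\varphi_s\|^2\,\dd s=\pi\sqrt N\,.
\end{align*}
By the spectral theorem and Chebyshev's inequality, the region $|s-s_0|>s_0/2$ contributes at most $C/(\tau s_0^2)+C/s_0=o(\sqrt N)$ to the last integral. So there is $s$ with $|s-s_0|\le s_0/2$ such that $\varphi\deq\varphi_s$ satisfies
\begin{align}\label{mass}
 \|\one_\Lambda\varphi\|^2\ge\|\varphi\|^2/C\,,\qquad\qquad\|\varphi\|\ge\|A-s-\ii\tau\|^{-1}\ge1/(2\sqrt N)\,.
\end{align}

Let $z_0$ be the solution of larger modulus of $z-\lambda^2/z=s+\ii\tau$. Then $z_0=s+o(1)$ and $\im z_0=\tau/(1+\lambda^2/|z_0|^2)\ge\tau/2$. Lemma~\ref{lem high} and the bound on $f-f_0$ yield
\begin{align}\label{error}
 \E\,\|G(z_0)f_0-\varphi\|^2\le CN^{-1/5}\|\varphi\|^2\,.
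\end{align}
We discard the spheres $S_r\subset\Lambda$ with $\|\one_{S_r}\varphi\|^2<\|\one_\Lambda\varphi\|^2/(2N)$. Together they carry at most half of $\|\one_\Lambda\varphi\|^2$. By~\eqref{mass} and~\eqref{error}, one of the remaining spheres satisfies
\begin{align*}
 \|\one_{S_r}\varphi\|^2\ge\frac{1}{CN^2}\,,\qquad\qquad\E\,\|\one_{S_r}(G(z_0)f_0-\varphi)\|^2\le CN^{-1/5}\|\one_{S_r}\varphi\|^2\,.
\end{align*}
By permutation invariance, $\varphi$ is constant on $S_r$. Chebyshev's inequality now gives $\E|S_r\setminus\mathcal{X}|\le CN^{-1/5}|S_r|$, and the claim follows.
\end{proof}

\subsection{Transfer to the disc}
We need the following standard form of the weak Harnack inequality.

\begin{lemma}\label{lem harnack}
Let $0<y\le1/4$, and let $h\ge0$ be superharmonic on $\{\im z>y\}$. Then, with a numerical constant $C$,
\begin{align*}
 \langle h\rangle_{\mathcal{D}}\le C\,\frac{1+|z|^2}{\im z}\,h(z)\,,\qquad\qquad\im z\ge2y\,.
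\end{align*}
\end{lemma}

\begin{proof}
For $z\in\mathcal{D}$, the disc of radius $1$ around $z$ contains $\mathcal{D}$, so $h(z)\ge\langle h\rangle_{\mathcal{D}}/4$ by the mean value inequality. The Green function of the half-plane with pole at $2\ii$ is
\begin{align*}
 \mathfrak{g}(z)=\frac12\log\Big(1+\frac{4(2-y)(\im z-y)}{|z-2\ii|^2}\Big)\,.
\end{align*}
It is bounded on $\partial\mathcal{D}$, and it vanishes on the boundary line and at infinity. By the minimum principle, $h\ge\langle h\rangle_{\mathcal{D}}\,\mathfrak{g}/C$ outside $\mathcal{D}$. Finally, $\mathfrak{g}(z)\ge\im z/(C(1+|z|^2))$ for $\im z\ge2y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop lower}]
Take $r$, $z_0$, $f_0$ and $\mathcal{X}$ from Lemma~\ref{lem packet}. Set $L\deq C_2\sqrt N$, with $C_2$ so large that the event
\begin{align*}
 \mathcal{E}\deq\big\{\sqrt N+\max_x|V_x|\le L\big\}
\end{align*}
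has probability $1-o(1)$. We assume that $\mathcal{E}$ occurs and that $|\mathcal{X}|\ge(1-N^{-1/10})|S_r|$. Steps~1 and~2 are deterministic. Note that $\log|B_k|\le Ck\log N$.

{\it Step 1. From $z_0$ to $\mathcal{D}$.}
Let $y\deq\tau/4$ and
\begin{align*}
 h_1(z)\deq\log\frac1y-\frac12\log|\mathcal{X}|-\avg_{x\in\mathcal{X}}\log|(G(z)f_0)(x)|\,.
\end{align*}
This function is superharmonic on $\{\im z>y\}$. It is nonnegative there, by Jensen's inequality and $\|G(z)f_0\|\le1/y$. By the definition of $\mathcal{X}$, we have $h_1(z_0)\le C\log N$. Lemma~\ref{lem harnack} thus provides a point $z_1\in\mathcal{D}$ with $h_1(z_1)\le CN^{9/10}\log N$.

For $x\in\mathcal{X}$, choose $w_x\in B_k$ maximizing $|G(w,x;z_1)|$. Then $|(G(z_1)f_0)(x)|\le|B_k|^{1/2}|G(w_x,x;z_1)|$. Consider
\begin{align*}
 h_2(z)\deq\log4+\frac12\log\frac{|B_k|}{|\mathcal{X}|}-\avg_{x\in\mathcal{X}}\log|G(w_x,x;z)|\,.
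\end{align*}
It is superharmonic and nonnegative on $\{\im z>1/4\}$, because $\sum_{w\in B_k}\|G(z)\delta_w\|^2\le16|B_k|$ there. Moreover, $h_2(z_1)\le h_1(z_1)+\log|B_k|$. A second application of Lemma~\ref{lem harnack} gives
\begin{align}\label{near}
 \avg_{x\in\mathcal{X}}\big\langle\log|G(w_x,x;\,\cdot\,)|\big\rangle_{\mathcal{D}}\ge-\frac12\log|S_r|-CN^{9/10}\log N\,.
\end{align}
It remains to replace $w_x$ by $o$.

{\it Step 2. Neighboring sites.}
Let $w,w'$ be neighbors. We have $H^j-V^j=\sum_{i<j}H^iAV^{j-1-i}$, and the absolute row sums of $H^i$ are at most $L^i$. Hence $|H^j(w,w')|\le jN^{-1/2}L^{j-1}$. In the expansion $G(w,w';z)=-\sum_{j\ge1}H^j(w,w')z^{-j-1}$ at $z=10L\ii$, the first term therefore dominates, and
\begin{align*}
 |G(w,w';10L\ii)|\ge\tfrac12N^{-1/2}(10L)^{-2}\,.
\end{align*}
Applying Lemma~\ref{lem harnack} to $\log4-\log|G(w,w';\,\cdot\,)|$ with $y=1/4$, we obtain, for all pairs of neighbors,
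\begin{align}\label{edge}
 \big\langle\log|G(w,w';\,\cdot\,)|\big\rangle_{\mathcal{D}}\ge-C\sqrt N\log N\,.
\end{align}

{\it Step 3. Moving along a path.}
For $x\in S_r$ and $z\in\mathcal{D}$, let $\Xi(x,z)$ be the smallest number in $[0,\infty]$ such that
\begin{align}\label{xi}
 |G(w',x)|\ge\mathrm{e}^{-\Xi(x,z)}\,|G(w,x)|\,|G(w,w')|
\end{align}
for all ordered pairs of neighbors $w,w'\in B_k$. By~\eqref{schur}, $G(w',x)=\xi_0+\xi_1/(V_w-\omega_w)$, where $\xi_0=G^{(w)}(w',x)$ and $\xi_1=g_w(w')g_w(x)$ do not depend on $V_w$. Since $|V_w-\omega_w|\ge\im z\ge1$, we have
\begin{align*}
 |\xi_1/(V_w-\omega_w)|\ge|G(w,x)|\,|G(w,w')|\,.
\end{align*}
On $\mathcal{E}$, we also have $|V_w-\omega_w|\le L+4$ by~\eqref{weak}. Thus~\eqref{site 2} and a union bound show that $\P(\mathcal{E},\,\Xi(x,z)>t)\le CLN|B_k|\,\mathrm{e}^{-t}$ for $t\ge1$. It follows that $\E\,\one(\mathcal{E})\,\Xi(x,z)\le Ck\log N$. With probability $1-o(1)$, we therefore have
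\begin{align}\label{xi bound}
 \avg_{x\in\mathcal{X}}\langle\Xi(x,\cdot\,)\rangle_{\mathcal{D}}\le2\avg_{x\in S_r}\langle\Xi(x,\cdot\,)\rangle_{\mathcal{D}}\le kN^{1/100}\,.
\end{align}
We iterate~\eqref{xi} along a shortest path from $w_x$ to $o$. This path stays in $B_k$, has at most $k$ steps, and does not depend on $z$. Set $Z(x,z)\deq\log(|S_r|^{1/2}|G(o,x;z)|)$. From~\eqref{near},~\eqref{edge} and~\eqref{xi bound} we get, with probability $1-o(1)$,
\begin{align}\label{final}
 \avg_{x\in\mathcal{X}}\langle Z(x,\cdot\,)\rangle_{\mathcal{D}}\ge-CN^{9/10}\log N-Ck\sqrt N\log N-k^2N^{1/100}\ge-N^{24/25}\,.
\end{align}

{\it Step 4. Conclusion.}
Since $Z_+\le\mathrm{e}^{2Z}/2$ and $\|G(z)\delta_o\|\le1$ on $\mathcal{D}$, we have $\avg_{x\in\mathcal{X}}Z(x,z)_+\le1$. Hence~\eqref{final} implies $\avg_{x\in\mathcal{X}}\langle Z(x,\cdot\,)_-\rangle_{\mathcal{D}}\le N^{24/25}+1$. By Markov's inequality and the lower bound on $|\mathcal{X}|$,
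\begin{align*}
 \avg_{x\in S_r}\big\langle\P\big(Z(x,\cdot\,)<-\eps N\big)\big\rangle_{\mathcal{D}}=o(1)\,.
\end{align*}
The probability does not depend on $x\in S_r$. We choose $z_*\in\mathcal{D}$ at which it is at most its average.
\end{proof}

\begin{thebibliography}{99}\footnotesize

\bibitem{AM} Aizenman, M., Molchanov, S.: \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157}, 245--278 (1993).

\bibitem{ASW} Aizenman, M., Shamis, M., Warzel, S.: \emph{Resonances and partial delocalization on the complete graph}, Ann. Henri Poincar\'e \textbf{16}, 1969--2003 (2015).

\bibitem{AW13} Aizenman, M., Warzel, S.: \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15}, 1167--1222 (2013); arXiv:1104.0969.

\bibitem{AW16} Aizenman, M., Warzel, S.: \emph{Boosted Simon--Wolff spectral criterion and resonant delocalization}, Comm. Pure Appl. Math. \textbf{69}, 2195--2218 (2016).

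\bibitem{BLPS} Baldwin, C.\,L., Laumann, C.\,R., Pal, A., Scardicchio, A.: \emph{The many-body localized phase of the quantum random energy model}, Phys. Rev. B \textbf{93}, 024202 (2016).

\bibitem{BES} Bao, Z., Erd\H{o}s, L., Schnelli, K.: \emph{Local stability of the free additive convolution}, J. Funct. Anal. \textbf{271}, 672--719 (2016).

\bibitem{BO} Becker, S., Oltman, I.: \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, arXiv:2609.20798 (2026).

\bibitem{BFSTV} Biroli, G., Facoetti, D., Schir\'o, M., Tarzia, M., Vivo, P.: \emph{Out-of-equilibrium phase diagram of the quantum random energy model}, Phys. Rev. B \textbf{103}, 014204 (2021).

\bibitem{CHH} Cowling, M., Haagerup, U., Howe, R.: \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387}, 97--110 (1988).

\bibitem{Der} Derrida, B.: \emph{Random-energy model: an exactly solvable model of disordered systems}, Phys. Rev. B \textbf{24}, 2613--2626 (1981).

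\bibitem{Gol} Goldschmidt, Y.\,Y.: \emph{Solvable model of the quantum spin glass in a transverse field}, Phys. Rev. B \textbf{41}, 4858--4861 (1990).

\bibitem{Her} Herman, M.: \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58}, 453--502 (1983).

\bibitem{Kle} Klein, A.: \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133}, 163--184 (1998).

\bibitem{LPS} Laumann, C.\,R., Pal, A., Scardicchio, A.: \emph{Many-body mobility edge in a mean-field quantum spin glass}, Phys. Rev. Lett. \textbf{113}, 200405 (2014).

\bibitem{MW20} Manai, C., Warzel, S.: \emph{Phase diagram of the quantum random energy model}, J. Stat. Phys. \textbf{180}, 654--664 (2020).

\bibitem{MW23} Manai, C., Warzel, S.: \emph{Spectral analysis of the quantum random energy model}, Comm. Math. Phys. \textbf{402}, 1259--1306 (2023).

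\bibitem{OAI} OpenAI: \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, github.com/openai/math (2026).

\bibitem{SW} Simon, B., Wolff, T.: \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39}, 75--90 (1986).

\bibitem{SS} Sorets, E., Spencer, T.: \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. \textbf{142}, 543--566 (1991).

\bibitem{Wel} Welch, L.\,R.: \emph{Lower bounds on the maximum cross correlation of signals}, IEEE Trans. Inform. Theory \textbf{20}, 397--399 (1974).

\end{thebibliography}

\end{document}
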